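\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_l}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
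\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[$K^F$-invariants for arbitrary reductive groups]
{$K^F$-invariants in irreducible representations of $G^F$,\\ when $G$ is any reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group with Frobenius map $F$, and $K$ an $F$-stable subgroup with finitely many orbits on the flag variety, such as a symmetric subgroup. We give a manifestly nonnegative formula for the dimension of the $K^F$-invariants in every irreducible representation of $G^F$, in terms of cells of equivariant perverse sheaves. We also prove that $\Ind_{K^F}^{G^F}(1)$ is a combination of Deligne--Lusztig characters for connected symmetric subgroups of symplectic groups and, in good characteristic, of adjoint exceptional groups. In those cases the dimension is given by an explicit finite sum.
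\end{abstract}
\maketitle

\section*{Introduction}

Fix a connected reductive group $G$ over the algebraic closure $k$ of a finite field $\Fq$ of characteristic $p$, a Frobenius map $F$ of $G$, and an $F$-stable closed subgroup $K$. This paper is about the integers
\[ \dim\pi^{K^F}=\langle\pi,\Ind_{K^F}^{G^F}(1)\rangle,\qquad \pi\in\Irr(G^F). \]
The case studied most is that of a \emph{symmetric} subgroup: $p$ is odd and $(G^\theta)^\circ\subseteq K\subseteq G^\theta$ for an involution $\theta$ commuting with $F$.

For symmetric $K$, Lusztig \cite{Lsym} evaluated the inner product of $\Ind_{K^F}^{G^F}(1)$ with each Deligne--Lusztig character. When $G=GL_n$ these characters span the class functions, and Henderson \cite{He} derived combinatorial formulas for all $\theta$ and $\pi$, extending a case treated in \cite{BKS}. In general they do not span, and answers have been found only in special situations. These include $G(\mathbb{F}_{q^2})/G(\Fq)$ for $G$ with connected centre \cite{Lgal} and for $SL_n$ \cite{SS}, and $Sp_{4n}(\Fq)/Sp_{2n}(\mathbb{F}_{q^2})$ for unipotent $\pi$ \cite{Zh}. For general pairs one has upper bounds \cite{She}, and Dagan's necessary conditions for nonvanishing \cite{Da}.

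We treat all $G$, all $F$, all $\pi$, and all $K$ with finitely many orbits on the flag variety. Lusztig attached to each two-sided cell $c$ a semisimple monoidal category $\cJ_c$. He showed that the representations $\pi$ in the family of $c$ correspond to the simple objects $\Theta_\pi$ of a twisted centre of $\cJ_c$ \cite{Lunip,Lnon}. The simple perverse sheaves on $G/K^\circ$ which are equivariant for a certain cover of a Borel subgroup are finite in number, and they too fall into cells $\cC$. Each of these is a module category over some $\cJ_c$, and if it is $F$-stable it has a character $\Theta_\cC$ in the same twisted centre. For connected $K$ our main result is
\[ \dim\pi^{K^F}=\sum_{F^*\cC=\cC}\dim\Hom(\Theta_\pi,\Theta_\cC) \]
(see Theorem \ref{main}, which also covers disconnected $K$). So cells account for the whole permutation representation, cuspidal constituents included. The Hecke algebra argument sketched in the introduction of \cite{He} reaches only the principal series.

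Here are some more concrete forms of the answer, for connected $K$. In type $A$ with connected centre,
\[ \dim\pi^{K^F}=\text{the number of $F$-stable cells lying over the family of $\pi$} \]
(Corollary \ref{typeA}). For a non-exceptional unipotent family of a split group, labelled by pairs $(x,\sigma)$ in a finite group $\Gamma$,
\[ \dim\pi_{x,\sigma}^{K^F}=\sum_{N\in Z_\Gamma(x)\backslash\Omega^{xF}}\langle\sigma,\epsilon_{x,N}\rangle_{Z_\Gamma(x)_N}, \]
where $\Omega$ is a finite $\Gamma$-set whose orbits are the cells, and the $\epsilon_{x,N}$ are linear characters (Theorem \ref{groupthm}). Finally, let $K$ be symmetric, and suppose that $G=Sp_{2n}$, or $(G,K)=(SO_{2n},GL_n)$, or $G$ is adjoint exceptional with $p$ good. Then for every $\pi$,
\[ \dim\pi^{K^F}=\sum_{(T,\lambda)}\frac{\langle\pi,R_T^\lambda\rangle}{|W(T)^F_\lambda|}\,\langle R_T^\lambda,\Ind_{K^F}^{G^F}(1)\rangle, \]
and every factor on the right is known (Corollary \ref{explicit}).

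The last formula can fail, for instance for $SO_9/(SO_3\times SO_6)$. For the pairs it does not cover, our answer is Theorem \ref{main}. We do not describe the module categories $\cC$ combinatorially, as one would need to do to obtain tableau formulas like those of \cite{He}.

Several ideas come from elsewhere. Characters of module categories over the Hecke category were introduced by Ben-Zvi and Nadler \cite{BN}. Truncation of such module categories is developed for Soergel bimodules in \cite{MMMTZ}, and \S2.1 is an analogue. Dagan \cite{Da} suggested that truncating by a relative $a$-function might detect individual members of a family. Frobenius traces of the Hecke category itself are studied in \cite{Et,Re}, where \cite{Re} also uses weights. Our weight argument rests on Bondarko's notion of weight decomposition \cite{Bo}.

After the preliminaries of \S1, we prove the main theorem in \S2, assuming one proposition whose proof is postponed to \S5. In \S3 we specialize it. The arguments of \S4 are independent, and use nothing from the other sections except \S1.1.

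\tableofcontents

\section{Review of Known Results}

Representations and sheaves have coefficients in $\Ql$, where $l\ne p$. For a $G$-variety $X$ defined over $\Fq$, we write $V_X$ for the permutation representation of $G^F$ on $X^F$.

\subsection{Uniform Functions}
A class function $\phi$ on $G^F$ is \emph{uniform} if it is a linear combination of Deligne--Lusztig characters $R_T^\lambda$. The orthogonality relations \cite[6.8]{DL} then give
\begin{equation}\label{unif}
\langle\pi,\phi\rangle=\sum_{(T,\lambda)}\frac{\langle\pi,R_T^\lambda\rangle\langle R_T^\lambda,\phi\rangle}{|W(T)^F_\lambda|}.
\end{equation}
The sum is over $G^F$-classes of pairs, and $W(T)^F_\lambda$ is the stabilizer of $\lambda$ in $W(T)^F$. The numbers $\langle\pi,R_T^\lambda\rangle$ were determined in \cite{Lbook,Ldisc}.

Let $K$ be symmetric, and write $\rk$ for $\Fq$-rank. If $f\in G^F$ and $f^{-1}Tf$ is $\theta$-stable, put $T_f=T\cap fKf^{-1}$ and $C_f=Z_G(T_f^\circ)$. For $t\in T_f^F$ put $\epsilon_f(t)=(-1)^{\rk C_f+\rk(Z_G^\circ(t)\cap C_f)}$. Let $\Xi_{T,\lambda}$ be the set of double cosets $T^FfK^F$ of such $f$ for which $\lambda|_{T_f^F}=\epsilon_f$.

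\begin{theorem}\label{lusztig}
\textup{(Lusztig, \cite[Theorem 3.3]{Lsym})}
\[ \langle R_T^\lambda,\Ind_{K^F}^{G^F}(1)\rangle=\sum_{f\in\Xi_{T,\lambda}}(-1)^{\rk T+\rk C_f}. \]
\end{theorem}

\subsection{Sheaves and Weights}
Our stacks are quotients of varieties by affine algebraic groups. For these, the six operations, weights, the decomposition theorem and relative hard Lefschetz are available \cite{BBD,LO,Sun}. A \emph{mixed complex} is a bounded mixed complex over some finite extension of $\Fq$. \emph{Pure} means pure of weight $0$. Fix $\sqrt q$ and put $A\sh i=A[i](i/2)$.

Groups $\Hom(A,B)$ are computed over $k$, so a power of Frobenius acts on them. If $A$ has weights $\le i$ and $B$ has weights $\ge j$, then $\Hom(A,B)$ has weights $\ge j-i$. We write $\hom(A,B)$ for the weight $0$ part. These subspaces are closed under composition, and a distinguished triangle over a finite field gives long exact sequences of them.

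For a stack $\cY$ with finitely many points, let $\cP(\cY)$ be the category of pure complexes, with morphism spaces $\hom$. The weight $0$ part of a geometric isomorphism between pure complexes is again an isomorphism. Hence every object of $\cP(\cY)$ is a direct sum of objects $M\sh i$, where $M$ runs over the finitely many simple perverse sheaves on $\cY$ over $k$. We call these $M$ the \emph{simple objects}. They satisfy $\hom(M,M)=\Ql$ and
\begin{equation}\label{pos}
\hom(M\sh i,N\sh j)=0\quad\text{if $i>j$, or if $i=j$ and $M\not\cong N$.}
\end{equation}
The notation $M\subset A$ means that $M$ is a direct summand of $A$. The quotient of an additive category by a subcategory is obtained by killing all morphisms which factor through the subcategory.

\subsection{The Hecke Category}
Let $B$ be an $F$-stable Borel subgroup, $T$ its torus quotient, and $W$ the Weyl group. Choose $n$ prime to $p$ such that $s^n=1$ for all semisimple $s\in G^F$. Let $\tilde B\to B$ be the pullback of the $n$-th power map of $T$. Then $Y=[G/\tilde B]$ is a gerbe over the flag variety with finite group $T[n]$. Put
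\[ \cH=\cP([G\backslash(Y\times Y)]), \]
with perversity and the duality $\DD$ normalized on a fibre $Y$. The simple objects $L_x$ are indexed by $x\in W\times\Irr(T[n])$. This is the sum of the monodromic Hecke categories of \cite{Lcs,LY} whose monodromy has order dividing $n$.

We use the following facts. For trivial monodromy see \cite{Lhecke,Ltensor,EW}, and in general \cite{Lcs,LY}.
\begin{enumerate}
\item[(H1)] Convolution $*$ makes $\cH$ a rigid monoidal category with unit $\delta$. The dual of $L$ is $L^\vee=\DD L^t$, where $t$ interchanges the factors $Y$. The functor $F^*$ is a monoidal autoequivalence.
\item[(H2)] Let $a(z)$ be the largest $i$ such that $L_z\sh{\pm i}\subset L_x*L_y$ for some $x,y$. This function is preserved by $\DD$, $t$ and $F^*$. The sums of shifts of those $L_x$ with $a(x)\ge a$ form a two-sided ideal $\cH_{\ge a}$. We also write $\cH_{>a}=\cH_{\ge a+1}$.
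\item[(H3)] Let $\cH_a^+$ be additively generated by $\cH_{>a}$ and the $L_x\sh i$ with $a(x)=a$, $i\ge a$. Define $\cH_a^{++}$ in the same way with $i>a$. Then $\cJ_a=\cH_a^+/\cH_a^{++}$, with the product $\circledast$ induced by $*$, is a \emph{multifusion category}: it is rigid monoidal and semisimple, with finitely many simple objects. Its indecomposable summands $\cJ_c$ are indexed by the two-sided cells $c$ with $a$-value $a$.
\item[(H4)] We have $\hom(\delta,L_z\sh i)=0$ for $i<a(z)$. The unit $\one$ of $\cJ_a$ is the sum of those $L_z\sh a$ with $a(z)=a$ and $\hom(\delta,L_z\sh a)\ne0$.
\end{enumerate}

For $L\in\cH$, define a complex of $G^F$-modules
\[ \chi(L)=R\Gamma(Y,(F,1)^*L). \]
The map $(F,1):Y\to Y\times Y$ is transversal to the $G$-orbits, so $(F,1)^*L_x$ is pure and perverse. Hence $\chi(L)$ is pure, and hard Lefschetz and duality give
\begin{equation}\label{dual}
H^i\chi(L_x)\cong H^{-i}\chi(L_x)\cong H^i\chi(\DD L_x)^*.
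\end{equation}
Apply the formula for $\chi$ to the constant sheaf on the $T[n]$-cover of the orbit indexed by $w$. Because $n$ kills the finite torus of type $w$, the result is the cohomology of the torus cover of a Deligne--Lusztig variety. So by \cite[7.7]{DL} every $\pi\in\Irr(G^F)$ occurs in some $H^*\chi(L_x)$. Let $a(\pi)$ be the largest value of $a(x)$ for which this happens. By \eqref{dual}, $a(\pi^*)=a(\pi)$.

In pointwise notation,
\begin{align*}
\chi(A*L)&=R\Gamma\big(Y\times Y,\ A(Fy,y')\otimes L(y',y)\big),\\
\chi(L*F^*A)&=R\Gamma\big(Y\times Y,\ L(Fz,z')\otimes A(Fz',Fz)\big).
\end{align*}
The substitution $(y,y')=(z',Fz)$ is a universal homeomorphism. It gives a natural \emph{rotation} isomorphism
\begin{equation}\label{rot}
\chi(A*L)\cong\chi(L*F^*A).
\end{equation}
Rotating $A$ and then $A'$ is the same as rotating $A*A'$.

\subsection{Twisted Traces}
Let $\cJ$ be a multifusion category with a monoidal autoequivalence $F$, and write the product as juxtaposition. A \emph{twisted trace} is a contravariant linear functor $\Theta$ from $\cJ$ to finite-dimensional vector spaces, together with natural isomorphisms
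\[ r_A:\Theta(AL)\to\Theta(L\,FA),\qquad r_{AA'}=r_{A'}r_A. \]
Twisted traces form a category $\cZ(\cJ,F)$. Passing to representing objects identifies it with a twisted Drinfeld centre, which is a category of functors between semisimple bimodule categories. It is therefore semisimple, with finitely many simple objects \cite[\S2]{ENO}.

An \emph{$F$-module} is a finite semisimple $\cJ$-module category $\cM$ with an autoequivalence $F$ and coherent isomorphisms $F(LM)\cong FL\,FM$. Its \emph{character} is the twisted trace
\[ \Theta_\cM(L)=\bigoplus_{M\text{ simple}}\Hom(L\,FM,M). \]
To define $r_A$, note that $\Theta_\cM(AL)$ and $\Theta_\cM(L\,FA)$ are both identified with $\bigoplus_{M,N}\Hom(L\,FN,M)\otimes\Hom(AM,N)$. Explicitly,
\begin{equation}\label{modrot}
r_A\big(g\circ(Af)\big)=f\circ(L\,Fg)\qquad(f:L\,FN\to M,\ \ g:AM\to N).
\end{equation}
For $C\in\cJ$, the same rule makes $P_C(L)=\bigoplus_{N}\Hom(L\,FN,NC)$ a twisted trace, where $N$ runs over the simple objects of $\cJ$.

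\begin{lemma}\label{yoneda}
\begin{enumerate}
\item $\Hom(P_C,\Theta)=\Theta(C)$.
\item If $\cJ$ is indecomposable and $e\ne0$ is an $F$-stable summand of $\one$, restriction is an equivalence $\cZ(\cJ,F)\to\cZ(e\cJ e,F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $v\in\Theta(C)$, send $h:L\,FN\to NC$ to the image of $v$ under
\[ \Theta(C)\to\Theta(N^\vee NC)\to\Theta(N^\vee L\,FN)\to\Theta(L\,FN\,FN^\vee)\to\Theta(L). \]
The four maps come from evaluation, $h$, rotation and coevaluation. The triangle identities show that this assignment commutes with rotations, and that it is the identity when $\Theta=P_C$ and $v=\id_C$. So it is inverse to evaluation at $\id_C$, which proves (1).

Every simple object of $\cJ$ is a summand of some $AL$ with $A\in\cJ e$ and $L\in e\cJ$, and then $L\,FA\in e\cJ e$. So a twisted trace vanishing on $e\cJ e$ is zero, and the $P_C$ with $C\in e\cJ e$ generate both categories in (2). Restriction takes $P_C$ to $P_C$, so (2) follows from (1).
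\end{proof}

\section{The General Case}

In this section $X$ is a $G$-variety over $\Fq$ with finitely many $B$-orbits. Put
\[ \cY=[G\backslash(Y\times X)]=[\tilde B\backslash X],\qquad \cS=\cP(\cY), \]
with perversity normalized on $X$. Then $\cH$ acts on $\cS$ by convolution, compatibly with $F^*$. By relative hard Lefschetz, for simple $M$ and $N$ the objects $N\sh i$ and $N\sh{-i}$ have the same multiplicity in $L_x*M$.

\subsection{Cells}
For simple $M\in\cS$, let $a(M)$ be the largest $a$ such that $M\subset L*M'$ for some $L\in\cH_{\ge a}$ and $M'\in\cS$. The resulting subcategories $\cS_{\ge a}$ and $\cS_{>a}$ are stable under $\cH$ and $F^*$. Let $\cS_a^+$ be additively generated by $\cS_{>a}$ and the $M\sh i$ with $a(M)=a$, $i\ge0$. Define $\cS_a^{++}$ likewise with $i>0$. The quotient $\cM_a=\cS_a^+/\cS_a^{++}$ is semisimple, and its simple objects are the $M$ with $a(M)=a$.

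\begin{lemma}\label{module}
\begin{enumerate}
\item If $a(x)=a(M)=a(N)=a$ and $N\sh i\subset L_x*M$, then $|i|\le a$.
\item Convolution and $F^*$ make $\cM_a$ an $F$-module over $\cJ_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Work in $\cS/\cS_{>a}$, on which $\cH_{>a}$ acts as zero. Let $b$ be the largest $i$ occurring in (1), and let it be attained by $x,M,N$. Both $N\sh b$ and $N\sh{-b}$ are summands of $L_x*M$, so there is a nonzero map $L_x*M\to L_x*M\sh{-2b}$. By adjunction there is a nonzero map $L_x^\vee*L_x*M\to M\sh{-2b}$. By (H2), its source is a sum of objects $N'\sh j$ with $j\ge-a-b$. Now \eqref{pos} gives $-a-b\le-2b$, which proves (1).

By (1), $\cH_a^+*\cS_a^+\subseteq\cS_a^+$, and the product lies in $\cS_a^{++}$ if either factor lies in $\cH_a^{++}$ or $\cS_a^{++}$. So the action descends, and it remains to show that $\one\circledast-$ is an equivalence.

Let $M\subset L*M'$ with $a(M)=a$ and $L\in\cH_{\ge a}$, and let $\iota:\delta\to L*L^\vee$ be the coevaluation. Then $\iota*L$ is split injective, and hence so is $\iota*M$. Since $\hom(M,M)$ is a field, some component $\delta\to L_z\sh i$ of $\iota$ induces a split injection $M\to L_z\sh i*M$. Here $a(z)\ge a$ by (H2), so $a(z)=a$. By (1) and (H4), $i=a$ and $L_z\sh a\subset\one$. Thus $M\subset\one\circledast M$. The matrix of $\one\circledast-$ is therefore idempotent, and is the identity plus a nonnegative matrix. So it is the identity.
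\end{proof}

A \emph{cell of $X$} is an indecomposable summand $\cC$ of one of the module categories $\cM_a$. It is acted on nontrivially by exactly one $\cJ_c$, and we say that it \emph{lies over} $c$. The cells can be read off from the leading coefficients of the action of the $L_x$ on the Grothendieck group of $\cS$. They are permuted by $F^*$, and
\[ \Theta_{\cM_a}=\bigoplus_{F^*\cC=\cC}\Theta_\cC, \]
the sum being over the $F$-stable cells in $\cM_a$.

\subsection{The Multiplicity Formula}
For $\pi\in\Irr(G^F)$ and $L\in\cH^+_{a(\pi)}$, put
\[ \Theta_\pi(L)=\Hom_{G^F}(H^0\chi(L),\pi), \]
with the rotations \eqref{rot}.

\begin{theorem}\label{main}
\begin{enumerate}
\item Each $\Theta_\pi$ descends to a twisted trace on $\cJ_{a(\pi)}$. The map $\pi\mapsto\Theta_\pi$ is a bijection from $\{\pi\mid a(\pi)=a\}$ to the set of simple objects of $\cZ(\cJ_a,F^*)$.
\item For every $\pi$, with $a=a(\pi)$, there is an isomorphism
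\[ \Hom_{G^F}(\pi,V_X)\cong\Hom(\Theta_\pi,\Theta_{\cM_a})=\bigoplus_{F^*\cC=\cC}\Hom(\Theta_\pi,\Theta_\cC). \]
It is equivariant for the automorphisms of $X$ commuting with $G$ and $F$.
\item Let $K$ be an $F$-stable subgroup with finitely many orbits on $G/B$. Take $X=G/K^\circ$ and $A=K^F/(K^\circ)^F$. Then, with $a=a(\pi)$,
\[ \dim\pi^{K^F}=\dim\Hom(\Theta_\pi,\Theta_{\cM_a})^A. \]
\end{enumerate}
\end{theorem}

Part (1) is a form of Lusztig's classification \cite{Lunip,Lnon}. We prove it along with (2), so that no comparison of constructions is needed. Part (3) follows from (2), because $V_X^A=\Ind_{K^F}^{G^F}(1)$.

A simple twisted trace is supported on a single $\cJ_c$, and $c$ is then $F$-stable. The corresponding $\pi$ form the \emph{family} of $c$. If $\cC$ is an $F$-stable cell and $M\in\cC$ is simple, then $M\subset L\circledast F^*M$ for some $L$, so $\Theta_\cC\ne0$. Therefore the theorem implies:

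\begin{corollary}
The family of $c$ contains a constituent of $V_X$ if and only if some $F$-stable cell of $X$ lies over $c$.
\end{corollary}

The geometric input for the proof is the next proposition. Let $\cA$ be an additive category with a shift $\sh1$, and $\Phi$ an endofunctor commuting with the shift. Define $\Tr(\cA,\Phi)$ to be the quotient of $\bigoplus_{M\in\cA}\hom(\Phi M,M)$ by the relations
\[ u\circ f=f\circ\Phi u\quad(f:\Phi M\to N,\ u:N\to M),\qquad f\sh1=-f. \]
Taking $N=\Phi M$ and $f=\id$ shows that
\begin{equation}\label{push}
u=\Phi u\ \text{ in }\Tr(\cA,\Phi),\quad\text{for all }u:\Phi M\to M.
\end{equation}
For $L\in\cH$, put $\Phi_L(M)=L*F^*M$.

\begin{proposition}\label{trace}
There is an isomorphism
\[ \cl:\Tr(\cS,\Phi_L)\longrightarrow\Hom_{G^F}(H^0\chi(L),V_X), \]
natural in $L$ and equivariant for the automorphisms of $X$ commuting with $G$ and $F$. For $f:\Phi_LN\to M$ and $g:A*M\to N$, the classes of $g\circ(A*f)$ and $f\circ(L*F^*g)$ correspond under \eqref{rot}.
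\end{proposition}

This is proved in \S5. We will also apply it to the group $G\times G$ acting on $X=G$. In that case $V_X=\bigoplus_\pi\pi\boxtimes\pi^*$, and $\cS$ is identified with $\cH$, the action being $(L\boxtimes L')*M=L*M*L'^t$. The $a$-functions of $G\times G$ are additive. By (H2) and (H3), the simple object $L_z$ of $\cS$ has $a$-value $2a(z)$. So $\cM_{2a}$ is, up to a shift, the regular bimodule $\cJ_a$.

\subsection{Truncation}
Let $V_a$ and $V_{>a}$ be the sums of the isotypic components of $V_X$ with $a(\pi)=a$ and $a(\pi)>a$ respectively.

\begin{lemma}\label{lower}
For $L\in\cH$, the classes of maps $\Phi_LM\to M$ with $M\in\cS_{>a}$ span $\Hom_{G^F}(H^0\chi(L),V_{>a})$.
\end{lemma}
\begin{proof}
Let $E\subseteq H^0\chi(L)$ be the intersection of the kernels of $H^0\chi(u)$, over all $u:L\to L_2$ with $L_2\in\cH_{>a}$. By taking direct sums, we see that $E$ is the kernel for a single such $u$. We first show that the classes in question span the space of maps vanishing on $E$.

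Suppose $M\subset L_1*M'$. By adjunction, any map $\Phi_LM\to L_1*M'$ factors through the map $\Phi_LM\to\Phi_{L_1*L_1^\vee*L}M$ induced by $\iota:\delta\to L_1*L_1^\vee$. Hence so does any $f:\Phi_LM\to M$, and by naturality
\begin{equation}\label{factor}
\cl(f)\text{ factors through }H^0\chi(\iota*L).
\end{equation}
If $M\in\cS_{>a}$ we can take $L_1\in\cH_{>a}$, so $\cl(f)$ vanishes on $E$.

Conversely, a map vanishing on $E$ has the form $\psi\circ H^0\chi(u)$, by semisimplicity. By Proposition \ref{trace} and \eqref{push}, $\psi$ is the class of a map on an object $\Phi_{L_2}M$, and this object lies in $\cS_{>a}$. By naturality, $\psi\circ H^0\chi(u)$ is a class on the same object.

It remains to show that $E$ is the sum of the isotypic components with $a(\pi)\le a$. It contains these by the definition of $a(\pi)$. Let $a(\pi)>a$, and let $\psi:H^0\chi(L)\to\pi$ be any $G^F$-map. Choose $L'\in\cH_{>a}$ and a surjection $\psi':H^0\chi(L')\to\pi^*$. Extended by zero on the other K\"unneth summands, $\psi\otimes\psi'$ is a map
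\[ H^0\chi(L\boxtimes L')\to\pi\boxtimes\pi^*\subseteq V_G. \]
Apply Proposition \ref{trace} and \eqref{push} to $G\times G$. They show that this map is a class on an object $L_1=L*F^*M*L'^t$, which lies in $\cH_{>a}$. Since $L_1=(L_1\boxtimes\delta)*\delta$, \eqref{factor} shows that the map factors through $H^0\chi((\iota*L)\boxtimes L')$. So it vanishes on $E\otimes H^0\chi(L')$, and $\psi(E)=0$.
\end{proof}

\begin{proposition}\label{trunc}
For $L\in\cH_a^+$, the map $\cl$ induces an isomorphism
\[ \Theta_{\cM_a}(L)\cong\Hom_{G^F}(H^0\chi(L),V_a). \]
It is natural in $L$, equivariant, and compatible with rotations.
\end{proposition}
\begin{proof}
Write $\Phi=\Phi_L$. All constituents $\pi$ of $H^0\chi(L)$ have $a(\pi)\ge a$. So Proposition \ref{trace} and Lemma \ref{lower} identify the right-hand side with the quotient of $\Tr(\cS,\Phi)$ by the classes on objects of $\cS_{>a}$. This quotient is $\Tr(\cS/\cS_{>a},\Phi)$.

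Since $\Phi$ maps $\cS$ into $\cS_{\ge a}$, the natural map
\[ \Tr(\cS_{\ge a}/\cS_{>a},\Phi)\to\Tr(\cS/\cS_{>a},\Phi) \]
is bijective. Indeed $f\mapsto\Phi f$ respects the relations, and is an inverse by \eqref{push}.

The source is spanned by the spaces $\hom(\Phi M,M)$, computed modulo $\cS_{>a}$, with $M$ simple and $a(M)=a$. By Lemma \ref{module}, $\Phi M$ is a sum of objects $N\sh j$ with $j\ge0$. So by \eqref{pos} this space is $\Hom_{\cM_a}(L\circledast F^*M,M)$.

The relations come from pairs $f:\Phi M\to N\sh j$, $u:N\sh j\to M$ with $M,N$ simple. If both maps are nonzero, \eqref{pos} forces $j=0$ and $N\cong M$, with $u$ a scalar. Such a relation is trivial. This gives the isomorphism. Compatibility with rotations follows from \eqref{modrot} and the last assertion of Proposition \ref{trace}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $a(\pi)=a$.

\emph{Step 1: $\Theta_\pi$ vanishes on $\cH_a^{++}$.} It vanishes on $\cH_{>a}$ by definition. Suppose that $\pi$ occurs in $H^i\chi(L_x)$ with $a(x)=a$ and $i>a$. By \eqref{dual}, $\pi\boxtimes\pi^*$ occurs in $H^0\chi(L_x\sh i\boxtimes(\DD L_x)\sh i)$. This object lies in the category $\cH_{2a}^{++}$ of $G\times G$, on which $\Theta_{\cM_{2a}}$ vanishes. That contradicts Proposition \ref{trunc} for $X=G$.

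So $\Theta_\pi$ is a twisted trace on $\cJ_a$. For any $X$, Proposition \ref{trunc} now reads
\begin{equation}\label{decomp}
\Theta_{\cM_a}\cong\bigoplus_{a(\pi)=a}\Theta_\pi\otimes\Hom_{G^F}(\pi,V_X).
\end{equation}

\emph{Step 2: $\Theta_\pi\ne0$.} Choose $z$ with $a(z)=a$ such that $\pi$ occurs in $H^*\chi(L_z)$. Since $\cJ_a$ has a unit, there is $x$ with $a(x)=a$ and $L_z\sh{-a}\subset L_x*L_z$. Let $\eta$ be the Chern class of an ample equivariant line bundle on $G/B$. Placed on the middle factor $Y$ of the convolution, it acts on $L_x*L_z$. By relative hard Lefschetz, some composite
\[ L_z\sh a\to L_x*L_z\xrightarrow{\ \eta^a\ }L_x*L_z\sh{2a}\to L_z\sh a \]
is the identity. So $\eta^a$ is nonzero on the $\pi$-isotypic part of $H^*\chi(L_x*L_z)$.

Under \eqref{rot}, this operator becomes cup product with $(F^*\eta)^a$ on
\[ H^*(Y,(F,1)^*(L_z*F^*L_x)). \]
Cup product respects any direct sum decomposition of $L_z*F^*L_x$. Hence there is $y$ with $a(y)\ge a$ such that $\pi$ occurs in $H^*\chi(L_y)$ in two degrees differing by $2a$. Necessarily $a(y)=a$. By Step 1 and \eqref{dual}, the two degrees are $-a$ and $a$. Thus $\Theta_\pi(L_y\sh a)\ne0$.

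\emph{Step 3: the bijection.} Apply \eqref{decomp} to $G\times G$ and $X=G$, and evaluate on $-\boxtimes L'$ for a simple $L'\in\cJ_a$. By rigidity, the left-hand side becomes $P_C$, where $C$ is a dual of $L'^t$. Thus
\[ P_C\cong\bigoplus_{a(\pi)=a}\Theta_\pi\otimes\Theta_{\pi^*}(L'), \]
and $C$ runs over the simple objects of $\cJ_a$ as $L'$ does.

For a twisted trace $\Theta$, let $D(\Theta)$ be the sum of $\dim\Theta(L)$ over all simple $L$. By \eqref{dual}, $D(\Theta_{\pi^*})=D(\Theta_\pi)$. Let $\Theta$ be simple. Take its multiplicity on both sides using Lemma \ref{yoneda}(1), and sum over $L'$. This gives
\[ D(\Theta)=\sum_{a(\pi)=a}\dim\Hom(\Theta_\pi,\Theta)\,D(\Theta_\pi). \]
If $\Theta$ occurs in $\Theta_\pi$, then $D(\Theta_\pi)\ge D(\Theta)$, with equality only if $\Theta_\pi\cong\Theta$. So $\Theta$ occurs in exactly one $\Theta_\pi$, and is isomorphic to it. Together with Step 2, this proves (1). Part (2) now follows from \eqref{decomp}.\qed

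\section{Cases where $\cJ_c$ Comes from a Finite Group}

Keep $X$ as in \S2. Say that an $F$-stable two-sided cell $c$ is \emph{of type $\Gamma$}, for a finite group $\Gamma$, if $(\cJ_c,F^*)$ is Morita equivalent to $(\mathrm{Vec}_\Gamma,\id)$. This means that the two are complementary $F$-stable corners of one indecomposable multifusion category $\tilde\cJ$ with autoequivalence $F$.

\subsection{The Formula in Terms of $\Gamma$}
Let $c$ be of type $\Gamma$. A twisted trace on $(\mathrm{Vec}_\Gamma,\id)$ is just a conjugation-equivariant vector bundle on $\Gamma$. So Lemma \ref{yoneda}(2) and Theorem \ref{main}(1) label the family of $c$ as $\{\pi_{x,\sigma}\}$, where $x\in\Gamma$ is taken up to conjugacy and $\sigma\in\Irr(Z_\Gamma(x))$.

Let $\cM_c$ be the sum of the cells of $X$ over $c$. It extends to an $F$-module $\cM_c\oplus\cN$ over $\tilde\cJ$. Here $\cN$ is a semisimple category with an action of $\Gamma$ commuting with $F$. Let $\Omega$ be its set of simple objects. The $\Gamma$-orbits on $\Omega$ correspond to the cells over $c$. For $N\in\Omega^{xF}$, the stabilizer $Z_\Gamma(x)_N$ acts on the line $\Hom(xFN,N)$ by a character $\epsilon_{x,N}$.

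\begin{theorem}\label{groupthm}
We have
\[ \langle\pi_{x,\sigma},V_X\rangle=\sum_{N\in Z_\Gamma(x)\backslash\Omega^{xF}}\langle\sigma,\epsilon_{x,N}\rangle_{Z_\Gamma(x)_N}. \]
If $\Gamma$ is abelian, each $F$-stable cell over $c$ contributes a multiplicity-free sum of exactly $|\Gamma|$ of the $|\Gamma|^2$ members of the family.
\end{theorem}
\begin{proof}
The character of $\cM_c\oplus\cN$ restricts to $\Theta_{\cM_c}$ on one corner and to $\Theta_\cN$ on the other. So by Theorem \ref{main}, the left-hand side is the multiplicity of $\sigma$ in
\[ \Theta_\cN(x)=\bigoplus_{N\in\Omega^{xF}}\Hom(xFN,N). \]
The group $Z_\Gamma(x)$ permutes these lines as it permutes $\Omega^{xF}$, so the formula follows from Frobenius reciprocity.

If $\Gamma$ is abelian, $F$ acts on a stable orbit $\Gamma/\Gamma'$ by a translation. The orbit then contributes only for $x$ in one coset of $\Gamma'$. For each such $x$ it contributes a representation induced from a linear character of $\Gamma'$, which has $|\Gamma/\Gamma'|$ distinct constituents.
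\end{proof}

\subsection{The Type $A$ Case}
Suppose that $G$ has connected centre and that all its simple factors have type $A$. The stabilizers in $W$ of monodromies are then products of symmetric groups \cite[5.13]{DL}. So each $\cJ_c$ is a category of square matrices of vector spaces, on which $F^*$ acts by permuting the indices. Every $F$-stable $c$ is thus of type $\Gamma=1$, and its family has a single member $\pi_c$.

\begin{corollary}\label{typeA}
For such $G$, $\langle\pi_c,V_X\rangle$ is the number of $F$-stable cells of $X$ over $c$.
\end{corollary}

In particular, for connected symmetric subgroups of $GL_n$, all the formulas of \cite{He} count $F$-stable cells. The corollary gives the same description for every connected subgroup with finitely many orbits on the flag variety.

\subsection{The Split Unipotent Case}
Suppose that $F$ is split and that $c$ has trivial monodromy. The $L_x$ with trivial monodromy have Weil structures for which convolutions decompose over $\Fq$ and Frobenius acts trivially on all spaces $\hom$ \cite[\S3]{BY}. So $F^*$ is monoidally isomorphic to the identity on $\cJ_c$.

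Assume that $c$ does not involve one of the three exceptional two-sided cells of $E_7$ and $E_8$. Then $\cJ_c$ is Morita equivalent to $\mathrm{Vec}_\Gamma$, where $\Gamma$ is Lusztig's finite group attached to $c$ \cite{BFO}. Hence Theorem \ref{groupthm} applies. For classical groups $\Gamma$ is abelian, so its last assertion applies too.

\section{Cases where the Permutation Character is Uniform}

In this section $p$ is odd and good for $G$.

\subsection{A Criterion}
Let $s\in G$ be semisimple, $H=Z_G^\circ(s)$, and $u\in H$ unipotent. Write $A(u)$ for the component group of $Z_H(u)$. Call $\rho\in\Irr(A(u))$ \emph{principal} if $(u,\rho)$ occurs in the ordinary Springer correspondence of $H$.

If $s$ and $u$ are $F$-fixed, the $H^F$-classes in the $H$-class of $u$ are represented by the twists $u_b$, $b\in A(u)$. Each $F$-stable $\rho$ gives a function $u_b\mapsto\tr(bF,\rho)$, defined up to a scalar, which we extend by zero. As $(u,\rho)$ runs over the $F$-stable principal pairs, these functions span the same space as the Green functions $Q_T^H$. See \cite[\S24]{LcsV} and \cite{Sho}.

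\begin{lemma}\label{crit}
Let $X$ be any $G$-variety over $\Fq$. Suppose that for all $s$ and $u$, every constituent of the $A(u)$-module $H_c^*(X^{su})$ is principal. Then the character $\phi$ of $V_X$ is uniform.
\end{lemma}
\begin{proof}
Fix a semisimple $s\in G^F$. By the Grothendieck trace formula, $\phi(su_b)$ is the alternating trace of $bF$ on $H_c^*(X^{su})$. So $u\mapsto\phi(su)$ is a linear combination of Green functions of $H$. It is also invariant under $Z_G(s)^F$.

Let $T\subseteq H$ be an $F$-stable maximal torus. By the character formula \cite[4.2]{DL}, $\sum_\lambda\lambda(s)^{-1}R_T^\lambda$ is supported on the elements whose semisimple part is $G^F$-conjugate to $s$. Its value at $su$ is a nonzero constant times the $Z_G(s)^F$-average of $Q_T^H(u)$. Hence the part of $\phi$ supported on those elements is uniform. Now sum over the classes of $s$.
\end{proof}

\begin{lemma}\label{levi}
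Let $G$ be the identity component of $\tilde G$, and $X$ a $G$-conjugacy class of semisimple elements of $\tilde G$. Suppose that $Z_{\tilde G}(su)=R\ltimes U$, where $U$ is the unipotent radical. Then $H_c^*(X^{su})\cong H_c^*(X\cap R)$ as ungraded $(R\cap G)$-modules.
\end{lemma}
\begin{proof}
We have $X^{su}=X\cap(R\ltimes U)$. A semisimple element of $R\ltimes U$ has finite order prime to $p$, so it is $U$-conjugate to its image in $R$. The projection $X^{su}\to X\cap R$ is therefore onto, and its fibres are $U$-orbits, which are affine spaces. The base is a finite union of closed $R^\circ$-classes, and the projection is homogeneous over each. Integration along the fibres gives the isomorphism.
\end{proof}

\subsection{The Symplectic and Orthogonal Cases}
\begin{theorem}\label{classical}
Let $\tilde G$ be a symplectic or orthogonal group, $G=\tilde G^\circ$, and $t\in\tilde G$ a semisimple element such that $K=Z_G(t)$ is $F$-stable. Then the character of $V_{G/K}$ is uniform.
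\end{theorem}
\begin{proof}
The hypothesis of Lemma \ref{crit} does not involve $F$, so we may identify $X=G/K$ with the $G$-class of $t$. The group $Z_{\tilde G}(s)$ is a product of general linear groups and the isometry groups of the $(\pm1)$-eigenspaces of $s$. Let $m_i^\pm$ be the number of Jordan blocks of size $i$ of $u$ on these eigenspaces.

The Levi factor $R$ is a product of connected groups and the groups $O_{m_i^\pm}$, where $i$ is even in the symplectic case and odd in the orthogonal case. So $R/R^\circ$ is elementary abelian, with one generator $x_i^\pm$ for each nontrivial factor $O_{m_i^\pm}$. The group $A(u)$ is a subgroup of it, proper only because of the determinant conditions on the two eigenspaces.

If $m_i^\pm$ is odd, then $x_i^\pm$ is represented by $-1\in O_{m_i^\pm}$. This element is central in $R$, so it acts trivially on $X\cap R$. By Lemma \ref{levi}, each constituent $\rho$ of $H_c^*(X^{su})$ is trivial on the intersection of $A(u)$ with the group generated by these $x_i^\pm$. It therefore extends to a character of $R/R^\circ$ with
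\[ \rho(x_i^\pm)=1\quad\text{whenever $m_i^\pm$ is odd.} \]

Now apply, on each eigenspace, the description of the generalized Springer correspondence in \cite[\S\S11--13]{Licc}. The symbol of $(u,1)$ has an interval of $m_i$ entries for each generator $x_i$, and these entries lie alternately in the two rows. The symbol of $(u,\rho)$ is obtained by exchanging the rows on those intervals for which $\rho(x_i)=-1$. The pair is principal exactly when the defect is unchanged. In our situation only intervals of even length are exchanged, so $\rho$ is principal.
\end{proof}

Every involution of $Sp_{2n}$ is conjugation by some $t$ with $t^2=\pm1$, and its fixed subgroup is connected. The theorem also covers $GL_n\subset SO_{2n}$. For $K=S(O_a\times O_b)$, it applies to the sum of the permutation characters of the two rational forms of $K$.

It does not extend to $K=SO_a\times SO_b$. Let $X=SO_9/(SO_3\times SO_6)$, the variety of oriented nondegenerate $3$-dimensional subspaces, and let $u$ have Jordan type $(5,3,1)$. Then $X^u$ is a union of two affine spaces of the same dimension $d$. The group $A(u)$ permutes them through the character $\rho$ given by the determinant on the block of size $3$. Thus $\phi(u_b)=q^d(1\pm\rho(b))$. Since $(u,\rho)$ is cuspidal, $\phi$ is not uniform.

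\subsection{The Exceptional Cases}
\begin{theorem}\label{exceptional}
Let $G$ be simple and adjoint. If $G$ has type $E_6$ or $E_7$, the character of $V_X$ is uniform for every $G$-variety $X$ over $\Fq$. If $G$ has type $G_2$, $F_4$ or $E_8$, it is uniform for $X=G/G^\theta$, for every involution $\theta$ commuting with $F$.
\end{theorem}
\begin{proof}
We first recall that $s$ generates $Z(H)/Z(H)^\circ$ (cf.\ \cite{So}). Let $\alpha_0,\dots,\alpha_r$ be the simple roots together with the lowest root, with marks $m_i$, so that $\sum m_i\alpha_i=0$. Identify $k^\times$ with a subgroup of $\mathbb{Q}/\Z$. After conjugation, $\alpha_i(s)=\xi_i$ modulo $\Z$, where $\xi_i\ge0$ and $\sum m_i\xi_i=1$. The $\alpha_i$ with $\xi_i=0$ form a base for $H$. So the torsion of the character group of $Z(H)$ is cyclic of order $d=\gcd\{m_i\mid\xi_i\ne0\}$, generated by $\sum_{\xi_i\ne0}(m_i/d)\alpha_i$. This generator has the value $1/d$ at $s$, which proves the claim.

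Now $s$ acts trivially on $X^{su}$, and $Z(H)^\circ$ acts trivially on its cohomology. So every constituent $\rho$ of $H_c^*(X^{su})$ comes from the adjoint group of $H$.

By \cite{Licc}, in good characteristic an adjoint simple group has non-principal pairs only in types $B_n$ ($n\ge4$), $C_n$ ($n\ge6$), $D_n$ ($n\ge8$), $G_2$, $F_4$ and $E_8$. None of these is a subsystem of $E_6$ or $E_7$. So Lemma \ref{crit} proves the first assertion.

In the other three types, $X$ is a conjugacy class of involutions of $G$. The list leaves five possibilities for $H$, each with exactly one non-principal pair $(u,\rho)$ coming from its adjoint group. In each of them $u$ is distinguished, $R\cong A(u)$ is finite, and $\rho$ is linear. By Lemma \ref{levi}, $H_c^*(X^{su})$ is the permutation module on the set $X\cap R$, which consists of involutions. It therefore suffices to show that $\rho$ is nontrivial on $Z_R(t)$ for every involution $t\in R$.

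In three cases $H=G$, $R$ is $S_3$, $S_4$ or $S_5$, and $\rho$ is the sign character. Every involution commutes with a transposition, as required.

In the other two, $H$ is $\mathrm{Spin}_9\subset F_4$ or the half-spin group of type $D_8$ in $E_8$, and $Z(H)=\{1,s\}$. The Jordan type of $u$ is $(5,3,1)$ or $(7,5,3,1)$, and $|R|=8$. The character $\rho$ is the determinant on the sum of the blocks of sizes $1$ and $5$. Its kernel has order $4$, and contains the image of a lift to the spin group of the map which is $-1$ on that sum and $1$ elsewhere. As the sum has dimension $6$, this element has square $s$. So $\ker\rho$ is cyclic, and its only involution is $s$. If $\rho$ were trivial on $Z_R(t)$, we would have $t=s$ and $Z_R(t)=R$, which is absurd.
\end{proof}

Combining Theorems \ref{classical} and \ref{exceptional} with \eqref{unif} and Theorem \ref{lusztig}, we obtain:

\begin{corollary}\label{explicit}
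Let $K=(G^\theta)^\circ$. Suppose that $G=Sp_{2n}$, or that $(G,K)=(SO_{2n},GL_n)$, or that $G$ is simple adjoint of exceptional type. Then for every $\pi\in\Irr(G^F)$,
\[ \dim\pi^{K^F}=\sum_{(T,\lambda)}\frac{\langle\pi,R_T^\lambda\rangle}{|W(T)^F_\lambda|}\sum_{f\in\Xi_{T,\lambda}}(-1)^{\rk T+\rk C_f}. \]
\end{corollary}

\section{Traces of Correspondences}

It remains to prove Proposition \ref{trace}.

\subsection{Factoring through Pure Complexes}
\begin{lemma}\label{coend}
Let $\cK$ and $\cD$ be mixed complexes on a stack, of weights $\le0$ and $\ge0$ respectively. Composition identifies $\hom(\cK,\cD)$ with the quotient of
\[ \bigoplus_{P\text{ pure}}\hom(\cK,P)\otimes\hom(P,\cD) \]
by the relations $\gamma\alpha\otimes\beta=\alpha\otimes\beta\gamma$, for $\gamma\in\hom(P,P')$.
\end{lemma}
\begin{proof}
Let $A$ have weights $\le-1$ and let $P$ be pure. Then $\Hom(A,P)$ and $\Hom(A,P[1])$ have positive weights, so there is no nonzero map $A\to P[1]$ over a finite field. Now $\cK$ is an iterated extension of complexes each having a single weight $\le0$. By the vanishing just noted and the octahedral axiom, the pieces can be reordered. This gives a distinguished triangle
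\[ \cK'\to\cK\xrightarrow{\alpha}P\xrightarrow{\partial}\cK'[1], \]
with $P$ pure and $\cK'$ of weights $\le-1$.

If $\cD'$ has weights $\ge0$, then $\hom(\cK',\cD')=0$, so every element of $\hom(\cK,\cD')$ factors through $\alpha$. Taking $\cD'=\cD$ proves surjectivity. Taking $\cD'$ pure shows that every element of the quotient has the form $\alpha\otimes\beta$.

Suppose that $\beta\alpha=0$. Then $\beta=\beta_1\partial$ for some $\beta_1\in\hom(\cK'[1],\cD)$. Since $\cK'[1]$ has weights $\le0$, surjectivity gives a factorization $\beta_1=\beta_2\alpha_1$ through a pure complex. Hence $\alpha\otimes\beta=\alpha_1\partial\alpha\otimes\beta_2=0$.
\end{proof}

\subsection{Proof of Proposition \ref{trace}}
Let $p_1,p_2:[G\backslash(Y\times Y\times X)]\to\cY$ be the projections, and let $r$ be the map forgetting $X$. Then $\Phi_LM=p_{1!}(r^*L\otimes(Fp_2)^*M)$. On $\cY\times\cY$ put
\[ \cK_L=(p_1,Fp_2)_!\,r^*L,\qquad\cD=\Delta_*\omega_\cY, \]
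where $\Delta$ is the diagonal and $\omega_\cY$ is the dualizing complex. Both maps are representable, so these are mixed complexes, of weights $\le0$ and $\ge0$ respectively.

By Lang's theorem, the fibre product of $(p_1,Fp_2)$ with $\Delta$ is $[G^F\backslash(Y\times X^F)]$, and $r^*L$ pulls back to $(F,1)^*L$ on it. Base change and duality give
\[ \Hom(\cK_L,\cD)=H^0_c(\cY,\Delta^*\cK_L)^*=\Hom_{G^F}(H^0\chi(L),V_X). \]
Since $\chi(L)$ is pure, this whole space has weight $0$. It therefore equals $\hom(\cK_L,\cD)$.

For $M,N\in\cS$, we have $N\boxtimes\DD M=R\mathcal{H}om(\mathrm{pr}_2^*M,\mathrm{pr}_1^!N)$. Together with adjunction, this gives
\[ \hom(\cK_L,N\boxtimes\DD M)=\hom(\Phi_LM,N),\qquad\hom(N\boxtimes\DD M,\cD)=\hom(N,M). \]
Define $\cl(f)$, for $f:\Phi_LM\to M$, to be the composite $\cK_L\to M\boxtimes\DD M\to\cD$ of the maps corresponding to $f$ and $\id_M$. This is the Verdier trace of the cohomological correspondence $f$. It is natural in $L$, and equivariant by transport of structure.

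Since $\cY$ has finitely many points, every object of $\cP(\cY\times\cY)$ is a sum of objects $N\boxtimes\DD M$. So Lemma \ref{coend} presents $\hom(\cK_L,\cD)$ by generators $f\otimes u$, where $f:\Phi_LM\to N$ and $u:N\to M$. Such a generator maps to $\cl(u\circ f)$.

By the K\"unneth formula, the morphisms between the objects $N\boxtimes\DD M$ are spanned by composites of three kinds of maps: $\beta\boxtimes\id$, $\id\boxtimes\DD\alpha$, and the isomorphisms $N\sh i\boxtimes\DD(M\sh i)\cong N\boxtimes\DD M$. The corresponding relations are
\begin{gather*}
\beta f\otimes u=f\otimes u\beta,\qquad (f\circ\Phi_L\alpha)\otimes u=f\otimes\alpha u,\\
f\sh i\otimes u\sh i=(-1)^if\otimes u.
\end{gather*}
The first lets us replace $f\otimes u$ by $uf\otimes\id$. The other two then become the defining relations of $\Tr(\cS,\Phi_L)$. So $\cl$ is an isomorphism.

Finally, put $\cK'_A=(p_1,p_2)_!\,r^*A$. Maps $f:\Phi_LN\to M$ and $g:A*M\to N$ correspond to maps $\cK_L\to M\boxtimes\DD N$ and $\cK'_A\to N\boxtimes\DD M$. Let $\tau$ interchange the factors of $\cY\times\cY$. The trace of the composite of the two correspondences, taken in either order, is their Verdier pairing
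\[ \cK_L\otimes\tau^*\cK'_A\to(M\otimes\DD M)\boxtimes(\DD N\otimes N)\to\omega_{\cY\times\cY}. \]
This is the cyclicity of traces \cite[III.5.2]{SGA5}, a formal consequence of the six operations.

By Lang's theorem again, $\cK_L\otimes\tau^*\cK'_A$ is the pushforward of $A(Fy,y')\otimes L(y',y)$ from $[G^F\backslash(Y\times Y\times X^F)]$. For the composite $g\circ(A*f)$, this is the expression for $\chi(A*L)$ in \S1.3. For the composite $f\circ(L*F^*g)$, the base change isomorphism $F^*(A*M)\cong F^*A*F^*M$ introduces the substitution $(y,y')=(z',Fz)$. That substitution is the rotation \eqref{rot}, so the two classes correspond.\qed

\end{document}
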